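\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\newcounter{ndef}
\newcommand{\defn}{\refstepcounter{ndef}\medskip\noindent\textbf{Definition \thendef\ }}
\newcounter{nrem}
\newcommand{\rem}{\refstepcounter{nrem}\medskip\noindent\textbf{Remark \thenrem\ }}
\newcommand{\pf}{\noindent\textbf{Proof} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\Z}}
\newcommand{\ov}{\overline}
\newcommand{\Ag}{\mathsf{A}_g}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}

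\begin{document}

\title{Abelian varieties of small height\\ isogenous to no Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule
\vspace{.4cm}
\noindent\textbf{Abstract}

\medskip
\noindent Let $g\geq4$, and let $\mu_g$ be the essential minimum of the Faltings height on the moduli space of principally polarized abelian varieties of dimension $g$. We show that the abelian varieties which are isogenous to no Jacobian and have height at most $\mu_g+\varepsilon$ are Zariski dense. The constant $\mu_g$ is optimal. This gives a bounded height form of the theorems of Tsimerman and of Masser and Zannier. We deduce it from an adelic version of Hilbert's irreducibility theorem: in a family with big monodromy and maximal variation, the fibres whose Galois image contains the commutator subgroup of the geometric monodromy group are dense near every height above the essential minimum.

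\vspace{.4cm}
\hrule
\vspace{.4cm}
\noindent\textit{Keywords:} Faltings height, essential minimum, Jacobians, Hilbert irreducibility
\vspace{.4cm}
\hrule

\section{Introduction}

\noindent Let $\Ag$ be the moduli space of principally polarized abelian varieties of dimension $g$. When $g\geq4$, the abelian varieties isogenous to a Jacobian lie in a countable union of proper subvarieties of $\Ag$. Katz and Oort asked whether some algebraic point escapes them. Chai and Oort \cite{CO} showed that the Andr\'e--Oort conjecture gives a positive answer, and Tsimerman \cite{Ts} removed the hypothesis. Their examples have complex multiplication. Masser and Zannier \cite{MZ} then found Hodge generic examples, defined over fields of bounded degree.

None of these constructions gives a Zariski dense set of bounded height. For examples of bounded degree this is excluded by Northcott's theorem. Points of bounded height are nevertheless Zariski dense in $\Ag$, and this leads to a finer form of the question.

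\begin{question}\label{q}
Let $g\geq4$. Is there a real number $\theta$ such that the abelian varieties over $\ov\Q$ which have Faltings height at most $\theta$, and are isogenous to no Jacobian, are Zariski dense in $\Ag$? If so, what is the infimum of these $\theta$?
\end{question}

\noindent We prove that the answer is yes, and that the infimum is the essential minimum of the Faltings height.

Density theorems at bounded height, for points avoiding a countable union of subvarieties, are due to Amoroso and David \cite{AD} for subvarieties of tori and to Ratazzi \cite{Ra} for subvarieties of abelian varieties. There one avoids the torsion subvarieties, and the bound is the height of the subvariety divided by its degree. For Hodge loci, Baldi, Binyamini and Urbanik \cite{BBU} prove that the Hodge generic algebraic points are analytically dense.

Our answer goes through the Galois representation on all the torsion points. For families over a rational base, this representation is known to be large at most rational points (Duke \cite{Du}; Landesman, Swaminathan, Tao and Xu \cite{LSTX}; Zywina \cite{Zy}). In those results the degree is fixed and the height grows. We prove a counterpart in which the height is prescribed and the degree grows.

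\subsection{Heights and monodromy}

\noindent Let $k\subset\ov\Q\subset\C$ be a number field. Let $S$ be a smooth, geometrically irreducible, quasi-projective variety over $k$, of dimension $n\geq1$. A \emph{family} over $S$ is a principally polarized abelian scheme $\mathcal{A}\to S$ of relative dimension $g\geq1$. We write $h_F(x)$ for the stable Faltings height of $\mathcal{A}_x$, and $h_W$ for the absolute logarithmic Weil height on $\mathbb{P}^1$. Arithmetic intersection numbers are always divided by the degree over $\Q$ of the base field.

\defn Let $\mathcal{X}$ be a normal integral scheme, projective and flat over $\mathcal{O}_k$, whose generic fibre is birational to $S$. Let $\ov D$ be a $\Q$-line bundle on $\mathcal{X}$ with a continuous semipositive metric. Assume that it is nef on the closed fibres and big on the generic fibre. The height attached to $\ov D$, which is defined on a dense open subset of $S$, is called a \emph{semipositive height}.

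\defn The \emph{essential minimum} $\mu(S,h)$ of a height $h$ is the infimum of the $\theta$ for which $\{x\in S(\ov\Q):h(x)\leq\theta\}$ is Zariski dense. We put $\mu_g=\mu(\Ag,h_F)$.

\medskip
\noindent The torsion of $\mathcal{A}$ defines a representation $\rho:\pi_1(S)\to\GSp_{2g}(\Zh)$. Put $\Gamma=\rho(\pi_1(S_{\ov\Q}))$, and let $\Gamma'$ be its closed commutator subgroup. For $x\in S(\ov\Q)$, let $G_x$ be the image of $\Gal(\ov\Q/k(x))$. It is defined up to conjugation by $\rho(\pi_1(S))$, and this group normalizes $\Gamma'$.

\defn The family has \emph{big monodromy} if $\Gamma$ is open in $\Sp_{2g}(\Zh)$. In that case $\Gamma'$ is open too, and we call a point $x$ \emph{full} if $G_x\supset\Gamma'$.

\medskip
\noindent The fibre at a full point has geometric endomorphism ring $\Z$ and Mumford--Tate group $\GSp_{2g}$.

\subsection{Results}

\noindent In the next two statements, $\mathcal{A}\to S$ has big monodromy and the moduli map $S\to\Ag$ is generically finite onto its image.

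\begin{thm}\label{main}
Let $h$ be the Faltings height or a semipositive height on $S$. For every $t\geq\mu(S,h)$ and every $\varepsilon>0$, the full points $x\in S(\ov\Q)$ such that
\[|h(x)-t|<\varepsilon\]
are Zariski dense in $S$.
\end{thm}

\begin{cor}\label{cor1}
Let $Y$ be a proper closed subset of $\Ag$, defined over $\ov\Q$. Assume that the geometric generic fibre of $\mathcal{A}$ is isogenous to no member of $Y$. For every $t\geq\mu(S,h_F)$ and every $\varepsilon>0$, the full points $x$ such that $|h_F(x)-t|<\varepsilon$ and $\mathcal{A}_x$ is isogenous to no member of $Y$ are Zariski dense in $S$.
\end{cor}

\noindent Isogenies are taken over an algebraically closed field, and need not respect the polarizations.

\begin{cor}\label{cor2}
Let $g\geq4$ and $t\geq\mu_g$. There are principally polarized abelian varieties $A_1,A_2,\ldots$ of dimension $g$, over number fields, with the following properties.
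\begin{enumerate}
\item[(i)] The heights $h_F(A_i)$ tend to $t$.
\item[(ii)] No $A_i$ is isogenous to a Jacobian or to a product of Jacobians.
\item[(iii)] Each proper closed subset of $\Ag$ over $\ov\Q$ meets the isogeny class of $A_i$ for only finitely many $i$.
\item[(iv)] The Galois image on the torsion of each $A_i$ contains $\Sp_{2g}(\Zh)$.
\end{enumerate}
\end{cor}

\rem The case $t=\mu_g$ answers Question \ref{q}. By the definition of $\mu_g$, conditions (i) and (iii) are incompatible when $t<\mu_g$.

\rem Theorem \ref{main} passes to uniform limits of semipositive heights. It therefore also holds for N\'eron--Tate heights and for the canonical heights of polarized dynamical systems.

\rem Without the Galois condition, Theorem \ref{main} is known in substance. Szachniewicz \cite{Sz} and Qu and Yin \cite{QY} approach the essential minimum by cutting with small sections of the bundle supplied by a duality theorem of Ikoma, and so do we. From \cite{Du,LSTX,Zy} we take the division of the primes into three ranges, treated by Serre's Frattini argument, by Frobenius elements, and by the isogeny estimate of Masser and W\"ustholz. What is new is the treatment of the middle range. We show that $O(\log L)$ closed points of degree $O(\log L)$, lying over two fixed primes, control all primes up to $L$. An algebraic integer of small height can be made to pass through all these points.

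\rem The proof gives no bound for the degree of $x$ in terms of $\varepsilon$. It also leaves open whether the abelian varieties of bounded height that \emph{are} isogenous to a Jacobian can be Zariski dense.

\section{A curve of nearly minimal height}

\noindent We use the following arithmetic form of the duality between pseudo-effective divisors and movable curves \cite[Theorem 6.4]{Ik}.

\begin{thm}\label{ikoma}\textnormal{(Ikoma)}
Let $\mathcal{X}$ be a normal projective arithmetic variety of dimension $n+1$, and let $\ov E$ be a $\Q$-line bundle on $\mathcal X$ with a continuous metric. If $\ov E$ is not pseudo-effective, there are a normal, generically smooth blow-up $\pi:\mathcal{X}'\to\mathcal{X}$ and an ample hermitian line bundle $\ov H$ on $\mathcal{X}'$ such that $\ov H^n\cdot\pi^*\ov E<0$.
\end{thm}

\noindent Here ample means that $H$ is ample, that the curvature is positive, and that $H^0(\mathcal{X}',mH)$ is generated by sections of supremum norm less than $1$ for large $m$. We write $\ov{\mathcal{O}(1)}$ for the adelic line bundle on $\mathbb{P}^1$ that defines $h_W$.

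\begin{prop}\label{curve}
Let $h$ be the semipositive height attached to $\ov D$. Let $S_0\subset S$ be a dense open subset, and let $\varepsilon>0$. There are, over a finite extension of $k$, a smooth geometrically irreducible curve $C\subset S_0$, with smooth completion $\ov C$, and a finite morphism $\varphi:\ov C\to\mathbb{P}^1$ such that:
\begin{enumerate}
\item[(i)] the map $\pi_1(C_{\ov\Q})\to\pi_1(S_{\ov\Q})$ is surjective;
\item[(ii)] the degree of $D$ on $\ov C$ is positive;
\item[(iii)] on $\ov C$ one has $\ov D\cdot\varphi^*\ov{\mathcal{O}(1)}\leq(\mu(S,h)+\varepsilon)\deg\varphi$.
\end{enumerate}
\end{prop}

\pf Put $\mu=\mu(S,h)$ and $\theta=\mu+\varepsilon/2$. Let $\ov E$ be $\ov D$ with its metric rescaled so that the attached height is $h-\theta$.

We claim that $\ov E$ is not pseudo-effective. Suppose that it is, and let $h'$ be the height of an ample hermitian line bundle $\ov{H'}$. For each rational $\eta>0$, some multiple of $\ov E+\eta\ov{H'}$ has a non-zero section of norm at most $1$. Hence $h-\theta+\eta h'\geq0$ on a dense open set. Since $D$ is big, we also have $h'\leq c_1h+c_2$ on a dense open set, with $c_1>0$ and $c_2$ independent of $\eta$. For small $\eta$, this contradicts the density of the points with $h\leq\mu+\varepsilon/4$.

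Theorem \ref{ikoma} thus gives $\mathcal{X}'$, with smooth generic fibre $X'$, and $\ov H$ such that
\begin{equation}\label{dual}
\ov H^n\cdot\ov D<\theta\,(H^n).
\end{equation}
Here and below we omit pull-backs. After shrinking $S_0$, we regard it as an open subset of $X'$.

For large $m$, the bundle $\ov M=m\ov H$ is very ample on $X'$. Moreover $H^0(X',M)$ has a $k$-basis $s_1,\ldots,s_N$ of integral sections of norm at most $1$, and $N=O(m^n)$. Consider $n+1$ sections
\[u_j=\sum_{i=1}^N\zeta_{ij}s_i\qquad(0\leq j\leq n),\]
where the $\zeta_{ij}$ are roots of unity. Their norms are at most $1$ at the finite places and at most $N$ at the infinite places.

Tuples of roots of unity are Zariski dense, so we may take the $u_j$ in general position. Then $u_1=\cdots=u_{n-1}=0$ defines a smooth geometrically irreducible curve $\ov C$. The curve $C=\ov C\cap S_0$ satisfies (i), by the Lefschetz theorem for quasi-projective varieties \cite[II.5.1]{GM} and because $\pi_1(S_{0,\ov\Q})$ surjects onto $\pi_1(S_{\ov\Q})$. The sections $u_0$ and $u_n$ have no common zero on $\ov C$, so $\varphi=u_n/u_0$ has degree $m^n(H^n)$. The degree of $D$ on $\ov C$ is $\delta=m^{n-1}(H^{n-1}\cdot D)$. It is positive because $D$ is big.

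Let $Z_j$ be the variety $u_1=\cdots=u_j=0$, with $Z_0=X'$. The induction formula for arithmetic intersection numbers expresses
\[\ov M^{\,n-j}\cdot\ov D\cdot Z_j-\ov M^{\,n-j+1}\cdot\ov D\cdot Z_{j-1}\]
as a weighted sum over the places $v$ of integrals of $\log\|u_j\|_v$. The measures are positive, because $\ov M$ and $\ov D$ are semipositive, and they have mass $\delta$. The difference is therefore at most $\delta\log N$.

On $\ov C$, the metric of $\varphi^*\ov{\mathcal{O}(1)}$ is that of $\ov M$ divided by $\max(\|u_0\|_v,\|u_n\|_v)$. In the same way, $\ov D\cdot\varphi^*\ov{\mathcal{O}(1)}\leq\ov D\cdot\ov M+\delta\log N$ on $\ov C$. Adding these inequalities and using (\ref{dual}), we obtain
\[\frac{\ov D\cdot\varphi^*\ov{\mathcal{O}(1)}}{\deg\varphi}\leq\theta+\frac{n\,(H^{n-1}\cdot D)}{(H^n)}\cdot\frac{\log N}{m}.\]
This gives (iii) when $m$ is large.\eop

\noindent The metric defining the Faltings height is singular at the boundary, so we truncate it. We need Masser's matrix lemma, in the form given in \cite{Au}. Let $A$ be principally polarized of dimension $g$ over a number field $K$, and let $\tau_\sigma$ be Siegel reduced period matrices of its conjugates. Then
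\begin{equation}\label{matrix}
\frac1{[K:\Q]}\sum_{\sigma:K\to\C}\operatorname{tr}\im\tau_\sigma\leq c(g)\max\{1,h_F(A)\}.
\end{equation}

\begin{lemma}\label{trunc}
Assume that $S\to\Ag$ is generically finite onto its image. There are a constant $c_0$ and semipositive heights $h_R$ on $S$, for $R>0$, such that
\[h_F\leq h_R\leq h_F+c_0e^{-2R/g}\max\{1,h_F\}.\]
\end{lemma}

\pf The minimal compactification $\Ag^*$ is projective over $\Z$, and the Hodge bundle $\omega$ is an ample $\Q$-line bundle on it. The Faltings height is the height attached to $\omega$ with its $L^2$ metric $\|\cdot\|$, which is semipositive on $\Ag(\C)$. For these facts see \cite[Chapter V]{FC}.

Let $\|\cdot\|_0$ be a Fubini--Study metric on $\omega$ over $\Ag^*(\C)$, and put $\psi=\log(\|\cdot\|/\|\cdot\|_0)$. For Siegel reduced $\tau$ we have $\psi=\frac12\log\det\im\tau+O(1)$, so $\psi$ tends to $+\infty$ at the boundary. The metric $\min(\|\cdot\|,e^R\|\cdot\|_0)$ therefore equals $e^R\|\cdot\|_0$ near the boundary, and is continuous on $\Ag^*(\C)$. It is semipositive, since a maximum of plurisubharmonic functions is plurisubharmonic.

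Take the closure of the image of $S$ in $\Ag^*\otimes\mathcal{O}_k$, and normalize it in $k(S)$. On this model the truncated metric defines a semipositive height $h_R$. The difference $h_R-h_F$ is the average of $\max(\psi-R,0)$ over the complex embeddings. Finally
\[\max(\psi-R,0)\leq\tfrac g2\,e^{2(\psi-R)/g}\ll e^{-2R/g}\operatorname{tr}\im\tau,\]
and (\ref{matrix}) applies.\eop

\section{Lemmas on Galois images}

\noindent The first lemma will take care of the very large primes.

\begin{lemma}\label{large}
There are constants $c_1,\kappa$, depending only on $g$, with the following property. Let $A$ be an abelian variety of dimension $g$ over a number field $K$, with $\End(A_{\ov\Q})=\Z$. Then $\Gal(\ov\Q/K)$ acts absolutely irreducibly on $A[\ell]$ for every prime
\[\ell>\bigl(c_1[K:\Q]\max\{1,h_F(A)\}\bigr)^\kappa.\]
\end{lemma}

\pf We use the isogeny estimate of Masser and W\"ustholz \cite{MW}, in the form \cite[Th\'eor\`eme 1.4]{GR}. For suitable $c_1$ and $\kappa$, it shows that every abelian variety $K$-isogenous to $A^2$ has an isogeny to $A^2$ of degree less than $\ell$.

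Let $W\subset A^2[\ell]$ be Galois stable. Compose $A^2\to A^2/W$ with such an isogeny. We get an element of $\End(A^2)=M_2(\Z)$ whose kernel on $A^2[\ell]$ is $W$. Thus $W=V\otimes A[\ell]$ for a subspace $V\subset\F_\ell^2$.

Taking $W$ inside the first factor shows that $A[\ell]$ is irreducible. Taking for $W$ the graph of an equivariant endomorphism shows that this endomorphism is a scalar.\eop

\noindent An element $\gamma\in\GSp_{2g}$ with multiplier $\nu$ has eigenvalues $\lambda_1,\ldots,\lambda_g$, $\nu/\lambda_1,\ldots,\nu/\lambda_g$. For an integer $c\geq1$, let $\Delta_c(\gamma)$ be the product of the expressions
\[\nu^{a_0}\lambda_1^{a_1}\cdots\lambda_g^{a_g}-1\qquad(a\in\Z^{g+1},\ 0<\max|a_i|\leq c)\]
and of their images under the Weyl group. It is a polynomial over $\Z$ in $\nu^{\pm1}$ and the coefficients of the characteristic polynomial, and it does not vanish identically. The next lemma is a form of an argument of Serre \cite{Se2}.

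\begin{lemma}\label{nori}
There is an integer $c$, depending only on $g$, with the following property. Let $\ell>c$ be prime and let $G\subset\GSp_{2g}(\F_\ell)$ be a subgroup. Assume that:
\begin{enumerate}
\item[(a)] every subgroup of index at most $c$ in $G$ is absolutely irreducible;
\item[(b)] $\Delta_c(\gamma)\neq0$ for some $\gamma\in G$.
\end{enumerate}
Then $G$ contains $\Sp_{2g}(\F_\ell)$.
\end{lemma}

\pf Suppose that there is a counterexample $(\ell_c,G_c)$ for each $c$. A non-principal ultraproduct gives a field $F$ of characteristic zero and a subgroup $G\subset\GSp_{2g}(F)$. Let $H$ be the identity component of the Zariski closure of $G$.

The group $G\cap H(F)$ has finite index in $G$ and is cut out by finitely many equations. It is therefore an ultraproduct of subgroups of bounded index. By (a) and Burnside's theorem, it spans $M_{2g}(F)$. So $H$ is reductive, and its centre consists of scalars.

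By (b), some element of $G$ has $\nu,\lambda_1,\ldots,\lambda_g$ multiplicatively independent. Hence $H$ contains a maximal torus of $\GSp_{2g}$, and its derived group is a semisimple subgroup of rank $g$ of $\Sp_{2g}$. By the Borel--de Siebenthal classification, such a subgroup is, over $\ov F$, a product of symplectic groups acting on an orthogonal sum. Irreducibility now gives $H=\GSp_{2g}$.

It follows that $G$ is absolutely irreducible on the Lie algebra $\mathfrak{sp}_{2g}$ and has no abelian subgroup of finite index. For almost all $c$ in the sense of the ultrafilter, $G_c$ is then irreducible on $\mathfrak{sp}_{2g}(\F_{\ell_c})$. By Jordan's theorem on linear groups of order prime to the characteristic, it also has elements of order $\ell_c$.

The logarithms of these elements $u$ span a non-zero $G_c$-stable subspace, hence all of $\mathfrak{sp}_{2g}(\F_{\ell_c})$. So the one-parameter groups $t\mapsto\exp(t\log u)$ generate the algebraic group $\Sp_{2g}$. For large $\ell_c$, Nori's theorem \cite[Theorem B]{No} says that $G_c$ contains every $\F_{\ell_c}$-point of order $\ell_c$ of the algebraic group so generated. These points generate $\Sp_{2g}(\F_{\ell_c})$, which is a contradiction.\eop

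\noindent We fix this $c$ from now on, and put $e=c!$. We say that $\gamma\in\GSp_{2g}(\F_\ell)$ has \emph{type I} if $\gamma^e$ has irreducible characteristic polynomial. We say that it has \emph{type II} if $\gamma^e$ has a simple eigenvalue in $\F_\ell$.

\begin{lemma}\label{types}
A subgroup of $\GSp_{2g}(\F_\ell)$ containing elements of both types satisfies condition (a). For $\ell$ large in terms of $g$, each type makes up a proportion at least $\beta=1/(2\,(2g)!)$ of every coset of $\Sp_{2g}(\F_\ell)$ in $\GSp_{2g}(\F_\ell)$.
\end{lemma}

\pf A subgroup of index at most $c$ contains the $e$-th power of every element. The element of type I shows that it is irreducible, so its commutant is a field. This field preserves the eigenline given by type II, so it is $\F_\ell$.

Fix a multiplier $\nu$. For type I, consider the maximal torus formed by the $t\in\F_{\ell^{2g}}^*$ with $t^{\ell^g+1}\in\F_\ell$. It has $\ell^g+1$ elements of multiplier $t^{\ell^g+1}=\nu$. If $t^e\in\F_{\ell^g}$, then $t^{2e}=\nu^e$. The other maximal subfields of $\F_{\ell^{2g}}$ have at most $\ell^{2g/3}$ elements. So all but $O(\ell^{2g/3})$ of these $t$ have type I.

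For type II, consider the split torus. It has $(\ell-1)^g$ elements of multiplier $\nu$. For all but $O(\ell^{g-1})$ of them, the $e$-th power has distinct eigenvalues.

In both cases a retained element has distinct eigenvalues. Its centralizer in $\Sp_{2g}(\F_\ell)$ thus has order $\ell^g+1$, respectively $(\ell-1)^g$. It is conjugate to at most $(2g)!$ elements of the torus. The conjugacy classes of the retained elements therefore fill a proportion at least $(1-o(1))/(2g)!$ of the coset.\eop

\begin{lemma}\label{glue}
Let $\ell_0\geq5$, and suppose that $\Gamma=\Gamma_0\times\prod_{\ell>\ell_0}\Sp_{2g}(\Z_\ell)$. Let $G$ be a closed subgroup of $\GSp_{2g}(\Zh)$. Assume that its projection to $\prod_{\ell\leq\ell_0}\GSp_{2g}(\Z_\ell)$ contains $\Gamma_0$, and that its reduction modulo $\ell$ contains $\Sp_{2g}(\F_\ell)$ for every $\ell>\ell_0$. Then $G\supset\Gamma'$.
\end{lemma}

\pf Let $G'\subset\Sp_{2g}(\Zh)$ be the closed commutator subgroup of $G$, and let $\ell>\ell_0$. The group $\Sp_{2g}(\F_\ell)$ is perfect, and no proper closed subgroup of $\Sp_{2g}(\Z_\ell)$ surjects onto it \cite{Se2}. So $G'$ projects onto $\Sp_{2g}(\Z_\ell)$.

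Suppose that the normal subgroup $G'\cap\Sp_{2g}(\Z_\ell)$ of $\Sp_{2g}(\Z_\ell)$ is proper. Its reduction modulo $\ell$ is then central. By Goursat's lemma, $\PSp_{2g}(\F_\ell)$ is a quotient of the projection of $G'$ to the product of the other factors. It is therefore a composition factor of the projection of $G'$ to $\Sp_{2g}(\Z_p)$ for some $p\neq\ell$.

If $p>\ell_0$, the only non-abelian composition factor of this projection is $\PSp_{2g}(\F_p)$. If $p\leq\ell_0$, its non-abelian composition factors have order at most $|\PSp_{2g}(\F_p)|<|\PSp_{2g}(\F_\ell)|$. Both cases are impossible.

Thus $G'$ contains $\prod_{\ell>\ell_0}\Sp_{2g}(\Z_\ell)$. Its projection to the remaining factors contains the commutator subgroup of $\Gamma_0$, and the lemma follows.\eop

\section{Full points above numbers of small height}

\begin{prop}\label{key}
Let $C$ be a smooth geometrically irreducible curve over $k$, carrying a family with big monodromy. Let $\varphi\in k(C)$ be non-constant. For every large integer $d$, there is a full point $x_d\in C(\ov\Q)$ such that $\varphi(x_d)$ is an algebraic integer of degree $d$ and
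\[h_W(\varphi(x_d))=O\Bigl(\frac{\log d}{d}\Bigr).\]
\end{prop}

\pf The implied constants depend only on $k$, the family and $\varphi$. After shrinking $C$, we may assume that $\varphi$ is a finite \'etale morphism onto an open subset $U\subset\mathbb{G}_m$. Choose a ring $\mathcal{O}=\mathcal{O}_k[1/N_0]$ over which:
\begin{itemize}
\item $\varphi$ extends to a finite \'etale morphism $\mathcal{C}\to\mathcal{U}$, with $\mathcal{U}$ open in $\mathbb{G}_{m,\mathcal{O}}$;
\item $\mathcal{C}$ is the complement of a finite \'etale divisor in a smooth proper curve with geometrically connected fibres;
\item the family extends to $\mathcal{C}$.
\end{itemize}
We write $F_y$ for the Frobenius class of a closed point $y$. Its characteristic polynomial on the $\ell$-adic Tate module has integer coefficients. It is independent of $\ell$, as long as $\ell$ differs from the residue characteristic.

We say that $x\in C(\ov\Q)$ \emph{passes through} a closed point $y$ of $\mathcal{C}$ if $x$ reduces to $y$ at some prime of $k(x)$ having the same residue field as $y$. In that case $G_x$ modulo $\ell$ contains a conjugate of $F_y$, for every $\ell$ other than the residue characteristic. We use the same term for points of $U$.

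Suppose that $z\in U(\ov\Q)$ passes through $\varphi(y)$, and that the fibre $\varphi^{-1}(z)$ is irreducible over $k(z)$. Then every point $x$ of this fibre passes through $y$. Indeed, the pull-back of $\mathcal{C}\to\mathcal{U}$ to the relevant valuation ring of $k(z)$ is finite \'etale, so it is the integral closure of that ring in $k(x)$.

\medskip
\noindent\emph{Step 1: the small primes.} The $2$-adic image of $\pi_1(C)$ is open in $\GSp_{2g}(\Z_2)$. By Chebotarev's theorem, there is a closed point $y_0$ of $\mathcal{C}$ for which the rational number $\Delta_c(F_{y_0})$ is not zero. Choose $\ell_0\geq\max(c,5)$, larger than the residue characteristic of $y_0$, such that for all $\ell>\ell_0$:
\begin{itemize}
\item $\Delta_c(F_{y_0})$ is not zero modulo $\ell$;
\item $\Gamma$ contains the factor $\Sp_{2g}(\Z_\ell)$;
\item the second assertion of Lemma \ref{types} holds.
\end{itemize}

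Let $\Pi$ be the image of $\pi_1(C)$ in $\prod_{\ell\leq\ell_0}\GSp_{2g}(\Z_\ell)$. Its Frattini subgroup is open \cite[\S10.6]{Se1}, and so defines a finite \'etale cover of $C$. Let $U'\to U$ be a connected finite \'etale Galois cover that dominates it, and let $Q$ be its group. By Chebotarev's theorem, there is a finite set $\Sigma_0$ of closed points of $\mathcal{U}$ whose Frobenius classes in $Q$ are defined and exhaust the conjugacy classes. We add $\varphi(y_0)$ to $\Sigma_0$.

Suppose that $z$ passes through every point of $\Sigma_0$. A subgroup of a finite group that meets every conjugacy class is the whole group, so $\Gal(\ov\Q/k(z))$ surjects onto $Q$. Hence $\varphi^{-1}(z)$ is irreducible. For $x$ in this fibre, $G_x$ surjects onto the Frattini quotient of $\Pi$, and therefore onto $\Pi$. In particular $\End(\mathcal{A}_{x,\ov\Q})=\Z$. Since $x$ passes through $y_0$, condition (b) holds for $G_x$ modulo every $\ell>\ell_0$.

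\medskip
\noindent\emph{Step 2: the primes up to $L$.} Fix two primes $\mathfrak{p}_1,\mathfrak{p}_2$ of $\mathcal{O}$ with different residue characteristics $p_1,p_2$, and let $L\geq2$. Let $i\in\{1,2\}$, and let $\ell\neq p_i$ be a prime with $\ell_0<\ell\leq L$.

The cover of $\mathcal{C}[1/\ell]$ defined by the $\ell$-torsion is tame along the boundary, because the generic points of the boundary have characteristic zero. By the specialization theorem for tame fundamental groups \cite[Expos\'e XIII]{SGA}, its reduction at $\mathfrak{p}_i$ is tame and still has geometric monodromy group $\Sp_{2g}(\F_\ell)$. The genus and the number of boundary points of a geometric component are thus $O(\ell^{3g^2})$.

Let $q$ be a power of the norm of $\mathfrak{p}_i$. Let $\Theta$ be a subset, stable under conjugation, of the coset of multiplier $q$ in $\GSp_{2g}(\F_\ell)$. We apply Weil's bound to the twists of the cover. The number of $\F_q$-points of $\mathcal{C}_{\mathfrak{p}_i}$ whose $q$-Frobenius lies in $\Theta$ is then
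\[\frac{|\Theta|}{|\Sp_{2g}(\F_\ell)|}\Bigl(q+O\bigl(\ell^{3g^2}\sqrt q\bigr)\Bigr).\]
Choose $q$ with $L^{7g^2}\leq q\ll L^{7g^2}$. By Lemma \ref{types}, if $L$ is large, each of the two types occurs modulo $\ell$ at a proportion at least $\beta/2$ of the $\F_q$-points.

Now pick $r$ of these points independently at random. The probability that some type is missed for some $\ell$ is at most $2L(1-\beta/2)^r$. This is less than $1$ for a suitable $r=O(\log L)$.

We make such a choice for $i=1$ and for $i=2$. The $q$-Frobenius of a point is a power of the Frobenius of the underlying closed point. We have therefore found a set $T_L$ of $O(\log L)$ closed points of $\mathcal{C}$, lying over $\mathfrak{p}_1$ and $\mathfrak{p}_2$ and each of degree $O(\log L)$, with the following property. If $x$ passes through every point of $T_L$, then $G_x$ modulo $\ell$ contains elements of both types whenever $\ell_0<\ell\leq L$. By Lemma \ref{types}, condition (a) then holds for these $\ell$.

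\medskip
\noindent\emph{Step 3: the algebraic integer.} Let $d$ be large. Put
\[L=\exp(d^{1/3}),\qquad\Sigma=\Sigma_0\cup\varphi(T_L).\]
The residue characteristics of the points of $\Sigma$ lie in a finite set $P$ that does not depend on $d$. For $p\in P$, let $g_p\in\F_p[X]$ be the product of the distinct minimal polynomials over $\F_p$ of the coordinates of the points of $\Sigma$ above $p$. It is squarefree and prime to $X$. Its degree is $O((\log L)^2)=O(d^{2/3})$, which is less than $d$.

Fix a prime $p'\notin P$ that is unramified in $k$. By the Chinese remainder theorem, there is a monic $f\in\Z[X]$ of degree $d$, with coefficients between $0$ and $p'^2\prod_{p\in P}p$, such that
\[f\equiv X^{d-\deg g_p}\,g_p\pmod p\quad(p\in P),\qquad f\equiv X^d+p'\pmod{p'^2}.\]
By Eisenstein's criterion, $f$ is irreducible over $k$. Let $z$ be a root. For large $d$ it lies in $U$. The Mahler measure of $f$ is $O(d)$, so $h_W(z)=O(\log d/d)$.

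A point of $\Sigma$ above a prime $\mathfrak{p}$ of $k$ corresponds to an irreducible factor of $f$ modulo $\mathfrak{p}$ of multiplicity one. By Hensel's lemma, $z$ passes through it. Let $x_d$ be a point of $\varphi^{-1}(z)$. By Step 1 this fibre is irreducible, so $x_d$ passes through $y_0$ and through every point of $T_L$.

\medskip
\noindent\emph{Step 4: the primes beyond $L$.} We have $[k(x_d):\Q]=O(d)$. The Faltings height is bounded above by a Weil height on the completion of $C$, and $h_W(z)$ is bounded. Hence $h_F(x_d)$ is bounded above independently of $d$.

Apply Lemma \ref{large} over the extensions of $k(x_d)$ of degree at most $c$. It gives condition (a) for all $\ell$ beyond a bound of size $O(d^\kappa)$. For large $d$ this bound is less than $L$.

So (a) and (b) hold for every $\ell>\ell_0$. By Lemma \ref{nori}, the reduction of $G_{x_d}$ modulo each such $\ell$ contains $\Sp_{2g}(\F_\ell)$. Since $G_{x_d}$ also surjects onto $\Pi$, Lemma \ref{glue} shows that $x_d$ is full.\eop

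\section{Proof of Theorem \ref{main}}

\noindent We use the following form of the equidistribution theorem for small points \cite[Lemme 6.1]{CT}. Let $\ov L$ be an ample semipositive adelic line bundle on a projective curve, with $\ov L^2=0$. Let $(x_d)$ be a sequence of distinct points with $h_{\ov L}(x_d)\to0$. Then, for every integrable adelic line bundle $\ov D$,
\begin{equation}\label{equi}
h_{\ov D}(x_d)\longrightarrow\frac{\ov D\cdot\ov L}{\deg L}.
\end{equation}

Assume first that $h$ is the semipositive height attached to $\ov D$. Let $S_0\subset S$ be a dense open subset. It is enough to find one full point $x$ of $S_0$ with $|h(x)-t|<2\varepsilon$. Take $C$ and $\varphi$ from Proposition \ref{curve}. By (i), the restriction of the family to $C$ has the same group $\Gamma$.

For a rational number $s\geq0$, put
\[\ov L_s=(2^{-s}\varphi)^*\ov{\mathcal{O}(1)},\qquad a(s)=\frac{\ov D\cdot\ov L_s}{\deg\varphi}.\]
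Apply Proposition \ref{key} to $2^{-s}\varphi$, over a finite extension of $k$ over which this function and $C$ are defined. We obtain distinct points $x_d$ of $C$. They are full over that extension, hence full over $k$. By (\ref{equi}), $h(x_d)$ tends to $a(s)$. It remains to choose $s$.

By (iii), we have $a(0)\leq\mu(S,h)+\varepsilon\leq t+\varepsilon$. By (ii), there are constants $b>0$ and $b'$ such that $h\geq b\,h_W\circ\varphi-b'$ on $C$. Evaluating at the $x_d$ gives $a(s)\geq bs\log2-b'$, so $a(s)$ tends to infinity with $s$.

At a place $v$, the logarithms of the metrics of $\ov L_s$ and $\ov L_{s'}$ differ by at most $|s-s'|\cdot\bigl|\log|2|_v\bigr|$. Since $\ov D$ is semipositive, the function $a$ is Lipschitz. There is therefore a rational $s\geq0$ with $|a(s)-t|\leq\varepsilon$. For this $s$ and large $d$, the point $x_d$ is as required.

Now let $h=h_F$, and assume that $\varepsilon\leq1$. By Lemma \ref{trunc}, we can choose $R$ such that $h_F\leq h_R\leq h_F+\varepsilon$ at all points with $h_F\leq t+2$. Then $\mu(S,h_R)\leq\mu(S,h_F)+\varepsilon\leq t+\varepsilon$. By the case just treated, the full points with $|h_R-(t+\varepsilon)|<\varepsilon$ are Zariski dense. At these points $h_F\leq h_R\leq t+2$, so $|h_F-t|<2\varepsilon$.\eop

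\section{Proof of Corollary \ref{cor1}}

\noindent By Theorem \ref{main}, it suffices to prove the following lemma. Its proof is Pink's argument for a single Galois generic point \cite[\S7]{Pi}, made uniform by means of (\ref{matrix}).

\begin{lemma}\label{hecke}
Under the hypotheses of Corollary \ref{cor1}, let $\theta\in\R$. The full points $x$ such that $h_F(x)\leq\theta$ and $\mathcal{A}_x$ is isogenous to a member of $Y$ are not Zariski dense in $S$.
\end{lemma}

\noindent Choose $M\geq3$ such that $\Gamma'$ contains the kernel of reduction modulo $M$ in $\Sp_{2g}(\Zh)$. Let $\Gamma(M)$ be the principal congruence subgroup of level $M$ in $\Sp_{2g}(\Z)$. We identify an element $a\in\GSp_{2g}(\Q)$ of positive multiplier $\nu$ with $a/\sqrt\nu\in\Sp_{2g}(\R)$, and we put
\[\deg a=[\Gamma(M):\Gamma(M)\cap a^{-1}\Gamma(M)a].\]
We need the equidistribution of Hecke points \cite{COU,EO}.

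\begin{thm}\label{eo}\textnormal{(Clozel--Oh--Ullmo, Eskin--Oh)}
Let $\xi\in\Sp_{2g}(\R)$, and let $(a_i)$ be a sequence with $\deg a_i\to\infty$. The finite sets $\Gamma(M)\backslash\Gamma(M)a_i\Gamma(M)\xi$ become equidistributed in $\Gamma(M)\backslash\Sp_{2g}(\R)$.
\end{thm}

\noindent\textbf{Proof of Lemma \ref{hecke}} We may replace $Y$ by the union of its conjugates over $k$. The hypothesis on the generic fibre is preserved, and the set of points considered becomes stable under $\Gal(\ov\Q/k)$.

Let $x$ be one of these points. By (\ref{matrix}), after replacing $x$ by a conjugate over $k$, the fibre $A=\mathcal{A}_x$ has a period matrix $\tau$ in a compact set that does not depend on $x$. Write $A(\C)=\C^g/\Lambda$.

A member $B$ of $Y$ isogenous to $A$ has the form $\C^g/\Lambda'$. Here $\Lambda'\subset\Lambda$ has finite index, and we may assume that it lies in $p\Lambda$ for no prime $p$. Since $\End(A_{\ov\Q})=\Z$, the Riemann form of $B$ is a rational multiple of that of $A$. So $B$ has a period matrix $a\tau$, with $a\in\GSp_{2g}(\Q)$ of positive multiplier.

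The conjugates of $B$ over $k(x)$ lie in $Y$. They correspond to the translates of $\Lambda'\otimes\Zh$ under $G_x$. Since $x$ is full, these include the lattices $\gamma\Lambda'$ for all $\gamma\in\Gamma(M)$. Hence the whole set $a\Gamma(M)\tau$ maps into $Y$.

We claim that $\deg a$ is bounded independently of $x$ and $B$. Otherwise we find $a_i$ with $\deg a_i\to\infty$, and a convergent sequence $\xi_i\to\xi$ in $\Sp_{2g}(\R)$, such that $\Gamma(M)a_i\Gamma(M)\xi_i$ lies above $Y$. The preimage of $Y$ in $\Gamma(M)\backslash\Sp_{2g}(\R)$ is a proper closed subset. Choose a compact set with non-empty interior that is disjoint from it. For large $i$, this compact set is also disjoint from the right translate of the preimage by $\xi_i^{-1}\xi$. It then misses $\Gamma(M)a_i\Gamma(M)\xi$, which contradicts Theorem \ref{eo}.

Thus $\Lambda'$ is stable under a subgroup of bounded index in $\Gamma(M)$. As $\Gamma(M)$ is finitely generated, $\Lambda'$ is stable under one fixed subgroup of finite index. This subgroup is absolutely irreducible, so its $\Z$-span contains $n_0M_{2g}(\Z)$ for some fixed $n_0\geq1$. By our normalization of $\Lambda'$, it follows that $\Lambda'\supset n_0\Lambda$. So $B$ is the quotient of $A$ by a subgroup of $A[n_0]$.

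Pass to a geometrically connected finite \'etale cover of $S_{\ov\Q}$ that trivializes $\mathcal{A}[n_0]$. There are finitely many subgroups of $\mathcal{A}[n_0]$. Each quotient on which a multiple of the polarization induces a principal one gives a morphism from the cover to $\Ag$. By the hypothesis on the generic fibre, the preimage of $Y$ under each of these morphisms is a proper closed subset. The images of these subsets in $S$, together with their conjugates over $k$, contain all the points considered.\eop

\section{Proof of Corollary \ref{cor2}}

\noindent We first choose a family. The principally polarized abelian varieties of dimension $g$ with a linear rigidification are represented by a smooth, geometrically irreducible, quasi-projective variety over $\Q$ \cite[Chapter 7]{GIT}. This variety is a torsor over the moduli stack under a projective linear group. The monodromy group of its universal family is therefore $\Sp_{2g}(\Z)$.

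Let $S$ be a general linear section of dimension $g(g+1)/2$. It is smooth and geometrically irreducible, and it has the same monodromy by \cite[II.5.1]{GM}. The map $S\to\Ag$ is dominant and generically finite, so $\mu(S,h_F)=\mu_g$. Since $g\geq3$, the group $\Sp_{2g}(\Z)$ is perfect, and hence $\Gamma'=\Sp_{2g}(\Zh)$.

Isogenous principally polarized abelian varieties have moduli points of the same transcendence degree. The hypothesis of Corollary \ref{cor1} therefore holds for every proper closed subset $Y$ of $\Ag$ over $\ov\Q$.

Let $Y_0$ be the closure of the locus of Jacobians. It contains the products of Jacobians, and its dimension $3g-3$ is less than $g(g+1)/2$. Let $Y_1,Y_2,\ldots$ be a list of all the proper closed subsets of $\Ag$ over $\ov\Q$. For each $i\geq1$, apply Corollary \ref{cor1} with $Y=Y_0\cup\cdots\cup Y_i$ and $\varepsilon=1/i$. Let $A_i$ be the fibre at one of the points obtained. The sequence $(A_i)$ satisfies (i)--(iv).\eop

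\begin{thebibliography}{99}

\bibitem{AD} F. Amoroso and S. David, Densit\'e des points \`a coordonn\'ees multiplicativement ind\'ependantes, \emph{Ramanujan J.} 5 (2001).

\bibitem{Au} P. Autissier, Un lemme matriciel effectif pour les vari\'et\'es ab\'eliennes, \emph{Bull. Soc. Math. France} 141 (2013).

\bibitem{BBU} G. Baldi, G. Binyamini and D. Urbanik, Algebraic Hodge generic points are dense, arXiv:2606.08882.

\bibitem{CO} C.-L. Chai and F. Oort, Abelian varieties isogenous to a Jacobian, \emph{Ann. of Math.} 176 (2012).

\bibitem{CT} A. Chambert-Loir and A. Thuillier, Mesures de Mahler et \'equidistribution logarithmique, \emph{Ann. Inst. Fourier} 59 (2009).

\bibitem{COU} L. Clozel, H. Oh and E. Ullmo, Hecke operators and equidistribution of Hecke points, \emph{Invent. Math.} 144 (2001).

\bibitem{Du} W. Duke, Elliptic curves with no exceptional primes, \emph{C. R. Acad. Sci. Paris} 325 (1997).

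\bibitem{EO} A. Eskin and H. Oh, Ergodic theoretic proof of equidistribution of Hecke points, \emph{Ergodic Theory Dynam. Systems} 26 (2006).

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{GR} \'E. Gaudron and G. R\'emond, Polarisations et isog\'enies, \emph{Duke Math. J.} 163 (2014).

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Ik} H. Ikoma, On the concavity of the arithmetic volumes, \emph{Int. Math. Res. Not.} (2015).

\bibitem{LSTX} A. Landesman, A. Swaminathan, J. Tao and Y. Xu, Surjectivity of Galois representations in rational families of abelian varieties, \emph{Algebra Number Theory} 13 (2019).

\bibitem{MW} D. Masser and G. W\"ustholz, Isogeny estimates for abelian varieties, and finiteness theorems, \emph{Ann. of Math.} 137 (1993).

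\bibitem{MZ} D. Masser and U. Zannier, Abelian varieties isogenous to no Jacobian, \emph{Ann. of Math.} 191 (2020).

\bibitem{GIT} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem{No} M. Nori, On subgroups of $\mathrm{GL}_n(\F_p)$, \emph{Invent. Math.} 88 (1987).

\bibitem{Pi} R. Pink, A combination of the conjectures of Mordell--Lang and Andr\'e--Oort, in \emph{Geometric methods in algebra and number theory}, Progr. Math. 235, Birkh\"auser, 2005.

\bibitem{QY} B. Qu and H. Yin, Arithmetic Demailly approximation theorem, \emph{Adv. Math.} (2024).

\bibitem{Ra} N. Ratazzi, Densit\'e de points et minoration de hauteur, \emph{J. Number Theory} 106 (2004).

\bibitem{Se1} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem{Se2} J.-P. Serre, Lettre \`a Marie-France Vign\'eras du 10/2/1986, in \emph{\OE uvres}, vol. IV, Springer, 2000.

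\bibitem{Sz} M. Szachniewicz, Existential closedness of $\ov\Q$ as a globally valued field via Arakelov geometry, arXiv:2306.06275.

\bibitem{Ts} J. Tsimerman, The existence of an abelian variety over $\ov\Q$ isogenous to no Jacobian, \emph{Ann. of Math.} 176 (2012).

\bibitem{Zy} D. Zywina, Families of abelian varieties and large Galois images, \emph{Int. Math. Res. Not.} (2023).

\end{thebibliography}

\end{document}
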